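# Tarski's problem for acylindrically hyperbolic groups, graph products and right-angled Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify right-angled Artin groups up to elementary equivalence, and prove that graph products preserve elementary equivalence of arbitrary vertex groups. We also prove that every acylindrically hyperbolic group $G$ with trivial finite radical is an elementary subgroup of $G*\mathbb Z$. All three results follow from one theorem about words: the truth of a formula is protected by boundedly many coincidences between subwords. The argument does not use the work of Sela or Kharlampovich–Myasnikov, and so gives a new proof that nonabelian free groups are elementarily equivalent.

## 1. Introduction

We write $\equiv$ for elementary equivalence and $\prec$ for elementary inclusion. Let $\Gamma$ be a finite simplicial graph and $A(\Gamma)$ its right-angled Artin group. For a set $U$ of vertices, $U^\perp$ is the set of vertices adjacent to all of $U$. Call $U$ *irreducible* if it is nonempty and does not span a join.

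**Theorem A.** Let $G$ be an acylindrically hyperbolic group with no nontrivial finite normal subgroup. Then $G\prec G*F$ for every free group $F$.

No finite generation is assumed. Examples include mapping class groups of closed surfaces of genus at least 3, $\mathrm{Out}(F_n)$ for $n\ge3$, and nonelementary hyperbolic groups with torsion and trivial finite radical.

**Theorem B.** Let $G$ and $G'$ be the graph products over $\Gamma$ of arbitrary groups $(G_v)$ and $(G'_v)$.

1. If $G_v\equiv G'_v$ for all $v$, then $G\equiv G'$. If $G_v\prec G'_v$ for all $v$, then $G\prec G'$.
2. Suppose the $G_v$ are nontrivial. Let $U$ be irreducible with $|U|\geq2$, and suppose $\langle G_v:v\in U\rangle$ is not infinite dihedral. Then $G\prec\langle G,t\mid [t,G_v]=1,\ v\in U^\perp\rangle$.

Call a vertex $v$ *removable* if $v^\perp=U^\perp$ for some irreducible $U\subseteq\Gamma\setminus\{v\}$ with $|U|\ge2$. A *core* of $\Gamma$ is obtained by deleting removable vertices, one at a time, until none remains.

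**Theorem C.** The core is unique up to isomorphism, and $A(\Gamma)\equiv A(\Delta)$ if and only if $\Gamma$ and $\Delta$ have isomorphic cores.

**Previous results.**

- Tarski's problem for free groups was solved by Kharlampovich–Myasnikov [KM] and Sela [S1].
- Sela obtained Theorem A for torsion-free hyperbolic groups [S2]. For free products he proved $G\equiv G*F$ and answered Vaught's question, which is Theorem B(1) for edgeless graphs [S3].
- For general acylindrically hyperbolic groups, André and Fruchter [AF] proved that the inclusion in Theorem A preserves $\exists\forall\exists$-formulas. They also treat nontrivial finite radicals, which we do not.
- Casals-Ruiz, Kazachkov and de la Nuez González [CKN] introduced a core and showed that it is an elementary invariant. They conjectured that it is a complete invariant of right-angled Artin groups, treated the Droms case, and conjectured a form of Theorem B.

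Theorem C proves the conjecture of [CKN], with one necessary correction. The definition in the arXiv version of [CKN] does not require irreducibility, and so gives the inequivalent groups $F_2\times F_2$ and $(F_2\times F_2)*\mathbb Z$ the same core.

**Plan.** Section 2 states the theorem on words, and Sections 3 and 4 prove it. Section 5 derives two general criteria from it. Sections 6–8 prove Theorems A–C.

## 2. Normal forms and patterns

### 2.1. Tripod normal forms

Let $\mathcal A$ be an alphabet with an involution $a\mapsto\bar a$, fixed points allowed. Suppose each letter has a value in a group $K$, compatibly with inversion. A *tripod normal form* is a set of *normal words*, containing the letters and closed under subwords and inversion, such that for some $b\ge2$:

- **(N1)** Each element of $K$ is the value of exactly one normal word.
- **(N2)** A word is normal if its subwords of length at most $b$ are.
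- **(N3)** If $p,q$ are normal and $pq$ is freely reduced, then $p=p'c$ and $q=c'q'$, and the normal word of $pq$ is $p'c''q'$, where $|c|,|c'|,|c''|\le b$.

We identify elements with their normal words. The basic example is a free group with its reduced words.

Put $\mathbb K=K*F_\infty$, where $F_\infty$ is free on an infinite set of *fresh letters*. The reduced words whose maximal subwords over $\mathcal A$ are normal give a tripod normal form on $\mathbb K$.

We allow extra structure on short elements. A *local structure* is a many-sorted structure $\mathcal B$, one of whose sorts is a set $P\subseteq K$ of elements of bounded normal length. For a group $L\supseteq P$, let $\mathcal B[L]$ be $\mathcal B$ together with the group $L$ and the inclusion $P\to L$. We treat multiplication and this inclusion as relations.

Until Section 5, formulas are evaluated in $\mathcal B[\mathbb K]$. Automorphisms of $\mathbb K$ that fix $K$ pointwise preserve all formulas.

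### 2.2. The recolouring theorem

Let $u$ be a finite tuple of normal words. A *position* is an occurrence of a letter in one of these words or in its formal inverse. An *interval* is a run of consecutive positions, and its *label* is the word it spells. A *pairing* is the order-preserving bijection between two intervals with the same label.

A *pattern* on $u$ is an equivalence relation on positions together with a set of *frozen* classes, such that:

- both are invariant under inversion;
- equivalent positions have the same label;
- a class equal to its own inverse is frozen;
- frozen positions with the same label are equivalent.

Write $R\le R'$ if $R'$ makes all the identifications and freezings that $R$ makes. Patterns form a lattice. The *complexity* of a pattern is the least number of pairings and frozen positions that generate it.

The *recolouring* $u_R$ is obtained by giving each unfrozen class a new fresh letter, with inverse classes getting inverse letters. Frozen positions keep their labels. The resulting words are normal.

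**Theorem 2.1 (Recolouring).** Let $\varphi(x,z)$ be a formula, where $x$ is a tuple of group variables and $z$ a tuple of variables of $\mathcal B$. There is $N$ such that, for all $u$ and $m$, some pattern $E$ on $u$ of complexity at most $N$ satisfies
$$\varphi(u_R,m)\iff\varphi(u,m)\qquad\text{for every pattern }R\ge E.$$

We say that $E$ *protects* $\varphi$ at $u$.

### 2.3. Three elementary facts

The first is Makanin's transfer move, in the form used in [AHT].

**Lemma 2.2.** The restriction to $u$ of a pattern of complexity $n$ on $(u,y)$ has complexity at most $3n$.

*Proof.* List the positions word by word, with those of $u^{\pm1}$ first. The generating pairings and their mirror images give at most $2n$ partial translations. Discard any that are the identity.

We eliminate the last position. Suppose two translations $g_1,g_2$ have domains $I_1\supseteq I_2$ ending there. Replace $g_2$ by $g_2g_1^{-1}\colon g_1(I_2)\to g_2(I_2)$. This preserves the generated equivalence relation. When only one translation involves the last position, shorten it by one. This preserves the relation on the remaining positions.

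Continue until only the positions of $u^{\pm1}$ remain. Finally, freeze a representative of each class that meets $u^{\pm1}$ and contained a frozen generator. ∎

Note also that $(E\vee R)|_u=E|_u\vee R$ for patterns $E$ on $(u,y)$ and $R$ on $u$.

**The graph of a pattern.** Our graphs may have self-inverse edges. Such an edge is a loop, of order two in the fundamental group. The *rank* of a connected graph is the number of unoriented edges outside a maximal tree. Identifying two vertices raises the rank by one. *Folding*, that is, identifying two edges with the same origin, does not raise it.

Let $\Omega(u)$ be the rose whose petals spell the words of $u$. To form $\Omega(R)$, identify $R$-equivalent edges, and then glue every endpoint of a frozen edge to the base point.

Imposing a pairing amounts to one vertex identification followed by folds, and the number of self-inverse edges is at most the rank. So the rank of $\Omega(R)$ is bounded in terms of the complexity and the number of words. Since the words are reduced, only the base point can have valence one.

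Cutting at the base point and at the branch points therefore divides $\Omega(R)$ into **boundedly many arcs**. Each frozen edge is an arc, and each word of $u$ is a concatenation of arcs.

The third fact is a version of Scott's lemma [Sc].

**Lemma 2.3.** Let
$$\theta\colon A_1*\dots*A_p*F_q\longrightarrow A'_1*\dots*A'_{p'}*F_{q'}$$
be onto, where the $A_i$ and $A'_j$ are nontrivial. Suppose $\theta$ embeds each $A_i$ in a conjugate of some $A'_j$. Then $p'+2q'\le p+2q$, and in case of equality $\theta$ is an isomorphism.

*Proof.* Represent $\theta$ by a simplicial map of Bass–Serre trees. Repeatedly collapse an edge mapped to a point, or fold two adjacent edges with the same image. Each time, replace the new vertex group by its image under $\theta$.

Vertex groups inject and edge stabilizers are trivial, so every move lowers the number of edge orbits. The process thus ends with an embedding of trees.

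A move that merges two vertex orbits is an isomorphism preserving $(p,q)$, unless both vertex groups are nontrivial, in which case $p$ drops. Any other move lowers $q$ by one and raises $p$ by at most one. ∎

## 3. Algebraic patterns

In Sections 3 and 4 we work in an $\aleph_1$-saturated elementary extension $M$ of a sufficiently large part of the set-theoretic universe. Words, patterns, groups and homomorphisms are internal, unless stated otherwise. **Finite always means standard finite.** Words may have nonstandard length.

Fix a finite tuple $u$ of normal words, and a countable $M_0\prec M$ containing $u$ and the normal form.

- A pattern on $u$ is *algebraic* if it has finite complexity and lies in $M_0$.
- A pattern or pairing is *subalgebraic* if it is contained in an algebraic pattern.
- A position is *algebraic* if some algebraic pattern freezes it.

The algebraic patterns form a countable directed set. We often use the following consequence of saturation.

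**(S)** An internal set covered by a countable directed family of internal sets is contained in one of them.

For example, an internal family of subalgebraic pairings and algebraic positions generates a subalgebraic pattern.

Positions in $M_0$ are algebraic, and subalgebraic pairings preserve algebraicity. An algebraic pattern has finitely many arcs, so each has an occurrence in $M_0$. Hence the end positions of all occurrences of its arcs are algebraic. In particular, neighbours of algebraic positions are algebraic.

Let $\mathcal A_0$ consist of $\mathcal A$ and the fresh letters of $u^{\pm1}$, and put $K_0=\langle\mathcal A_0\rangle$. A *$u$-word* $p$ is a concatenation of *constants*, meaning letters of $\mathcal A_0$, and intervals of $u$ with algebraic end positions. A pattern $R$ on $u$ recolours it to a word $p_R$, leaving constants unchanged.

The next proof adapts Saarela's polynomial method for word equations [Sa].

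**Lemma 3.1.** Let $p,q$ be $u$-words. If $p_R$ and $q_R$ have the same first $\ell$ letters for some $R$ of finite complexity, then the same holds for some algebraic $R$.

*Proof.* By (S), some algebraic $D$ freezes the ends of all intervals in $p$ and $q$. We may then view $p,q$ as concatenations of constants and unfrozen arcs of $D$. Let $r$ be the number of oriented unfrozen arcs, and let $n$ be the complexity of $R\vee D$.

Consider all triples $(p',q',\ell')$, with $p',q'$ such concatenations, for which some $R'\ge D$ of complexity at most $n$ makes the first $\ell'$ letters agree. We claim that the join of $D$ and at most $r$ such patterns does this for all these triples at once. By elementarity these patterns can then be chosen in $M_0$, which proves the lemma.

Let $V(R')$ be the space of $\mathbb Q$-valued functions on positions that are constant on classes and vanish on frozen ones. For $\chi\in V(D)$ and an unfrozen arc $e=e^0e^1\cdots$, put $\chi_e=\sum_j\chi(e^j)\xi^j\in\mathbb Q[\xi]$.

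Give constants the value zero. The difference of the generating polynomials of $\chi$ along $p'$ and $q'$ is $\sum_e a_e\chi_e$, with $a_e\in\mathbb Q[\xi]$ independent of $\chi$. The labels of $p',q'$ agree in the first $\ell'$ places. So a pattern $R'\geq D$ makes their recolourings agree there exactly when
$$\sum_e \xi^{-\ell'}a_e\,\chi_e\in\mathbb Q[[\xi]]\qquad\text{for all }\chi\in V(R').$$

Since $V(D)$ is internally finite-dimensional, an internally finite subset of these conditions on $\chi$ implies all of them. The corresponding vectors $(\xi^{-\ell'}a_e)_e$ generate a free $\mathbb Q[[\xi]]$-module of rank at most $r$. By Nakayama's lemma, at most $r$ of these vectors generate it, and their conditions imply all the others. Choose one pattern for each of them. ∎

**Lemma 3.2.**

(a) A pairing that matches two algebraic positions is subalgebraic.

(b) Let $Z$ be a set of arcs of an algebraic pattern $D$, of total length $|Z|$. A pairing between intervals running in $Z$ is subalgebraic if its length is at least $\varepsilon|Z|$ for some standard $\varepsilon>0$.

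*Proof.* (a) Apply Lemma 3.1 to the words read from the two positions, first rightwards and then leftwards.

(b) By (a), it suffices to find one matched pair of algebraic positions. We induct on the number of arcs in $Z$. Let $e$ be a longest one. If $|e|$ is finite, all positions over $Z$ are algebraic.

Otherwise, pass to a subpairing $J\to J'$ whose length is a non-infinitesimal fraction of $|e|$, and each of whose sides either avoids $e^{\pm1}$ or lies within one crossing of it. If both sides avoid $e^{\pm1}$, use induction.

So suppose $J$ lies in a crossing. Move $J$ by $D$ into a crossing that belongs to $M_0$, and shorten it so that its ends are at standard rational fractions of $|e|$, rounded. Now $J\in M_0$.

Suppose $J'$ avoids $e^{\pm1}$. By elementarity, some $J''\in M_0$ with the same label runs in $Z\setminus\{e\}$. By induction $J''\to J'$ is subalgebraic, so $J'$ starts at an algebraic position.

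Finally, suppose $J'$ lies in a crossing, which we may take in $M_0$. Divide that crossing into finitely many pieces in $M_0$, each shorter than $|J|/2$. Let $J''\in M_0$ be the first occurrence of the label of $J$ that starts in the same piece as $J'$.

If $J''\ne J'$, their offset is a period of this label, smaller than $|J|/2$. By the Fine–Wilf theorem it is a multiple of the least period. The shift of $J''$ by its least period is a pairing in $M_0$. So again $J'$ starts at an algebraic position. ∎

The next proposition is the heart of the proof. After subalgebraic identifications, any pattern of finite complexity becomes triangular.

**Proposition 3.3.** Let $E$ be a pattern on $u$ of finite complexity, and let $D$ be algebraic. There are a subalgebraic $S\ge D$ and finitely many intervals $e_1,\dots,e_r$ with algebraic end positions such that:

1. The positions of the $e_j^{\pm1}$ are unfrozen and pairwise inequivalent for $S$. Each word of $u$ is a concatenation of $S$-frozen positions and intervals $S$-equivalent to some $e_j^{\pm1}$.
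2. For $E\vee S$, the first position of $e_j$ is unfrozen and is equivalent to no other position of $e_j^{\pm1},\dots,e_r^{\pm1}$.

We call such an $S$, together with its intervals, *adapted to $E$*.

*Proof.* We maintain the following data:

- a subalgebraic pattern $S$;
- an internal family of disjoint intervals with algebraic ends, called *strands*, each considered with both orientations;
- a graph $\Theta$ covered by the strands, which are reduced paths in it.

The edges of $\Theta$ are the classes that meet strands, for the equivalence relation generated by $E\vee D$ and the pairings used so far. Endpoints of strands are the *marked* vertices. There will always be finitely many marked vertices, each component of $\Theta$ will have finite rank, and edges of $\Theta$ frozen by $E\vee S$ will be loops.

Initially $S=D$, the strands are one occurrence of each unfrozen arc of $D$, and $\Theta$ is their image in $\Omega(E\vee D)$. A *leaf* is a vertex incident to exactly one edge, that edge not being a loop. After each step below we discard whatever is no longer covered by strands.

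**Leaf step.** Suppose $v$ is a leaf, and let $I_\alpha$ be the oriented strands starting at $v$. Take initial intervals $J_\alpha\subseteq I_\alpha$ of a common length, as long as possible subject to being disjoint and having the same label. This length is positive.

The pairings between the $J_\alpha$ are subalgebraic by Lemma 3.2(a). Add them to $S$; this folds $\Theta$. Declare one $J_\alpha$ to be the next $e_j$, and remove all the $J_\alpha$ from the strands.

Since strands are reduced, the only strand positions over the edge leaving $v$ were the first positions of the $I_\alpha$. Their class is unfrozen, is unchanged by the new pairings, and meets no remaining strand. It is therefore never affected again. This gives (2) for $e_j$.

By maximality, one of three cases occurs. In each, the $J_\alpha$ end at algebraic positions.

- (i) Some $J_\alpha$ equals $I_\alpha$, whose end is algebraic.
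- (ii) Two of the $J_\alpha$ are followed by different letters. Then they end at the end of an arc of any algebraic pattern containing the pairings.
- (iii) Some strand has label $ja\bar j$, where $j$ is the common label and $a=\bar a$. Its pairing with its inverse is subalgebraic by Lemma 3.2(a), and freezes the middle position.

Only finitely many leaf steps can occur in succession. To see this, call a marked vertex *settled* if two strands leave it with different letters, or if one strand there is a single loop. Settled vertices are not leaves.

In case (i) the number of marked vertices drops, since the new endpoint is the image of a marked vertex other than $v$. Otherwise no strand disappears, $v$ is replaced by a settled vertex, and settled vertices remain settled. So the pair (number of marked vertices, number of unsettled ones) decreases lexicographically.

**Cutting step.** Suppose $\Theta$ is nonempty and has no leaf. Take a component, with $\lambda$ unoriented edges. We find an edge in it over which all strand positions are algebraic.

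Choose an algebraic $D'\ge S$ freezing the ends of all strands. Let $Z_0$ be the set of positions $D'$-equivalent to a strand position in our component. It consists of all positions over certain arcs of $D'$, so $Z_0\in M_0$.

The pattern $E\vee D'$ has at most $\lambda$ classes meeting $Z_0$, up to inversion. Among the patterns above $D'$ of no greater complexity than $E\vee D'$, choose $D''\in M_0$ minimizing this number. Our strands then run in a set of arcs of $D''$ of total length at most $\lambda$.

Cut the component at marked vertices, branch points and vertices carrying loops. This gives finitely many segments, so one of them, $f$, has length at least $\varepsilon\lambda$ for a standard $\varepsilon>0$. A strand entering $f$ crosses it entirely. By Lemma 3.2(b), the pairings between crossings of $f$ are subalgebraic.

A crossing either contains an end position of an arc of $D''$, or covers a non-infinitesimal fraction of such an arc. In both cases it contains an algebraic position. The edge under that position is as required.

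Freeze all strand positions over this edge, and remove them from the strands. This deletes the edge and marks at most two new vertices.

**Termination.** Consider the sum of the squares of the ranks of the components of $\Theta$. Leaf steps do not increase it. Cutting steps decrease it, because a separating edge in a graph without leaves has positive rank on both sides. So after finitely many steps no strand remains, and (1) holds by construction. ∎

Let $Q(R)$ be the free product of $K_0$ with the free group on the new letters of $R$. For $R\le R'$ there is a natural map $Q(R)\to Q(R')$ fixing $K_0$, which we write $\sigma\mapsto\sigma_{R'}$. For adapted $S$, put
$$\pi_S=K_0*\langle e_1,\dots,e_r\rangle\le Q(S).$$
In $Q(E\vee S)$ we have $e_j=\zeta_j\beta_j$, where $\zeta_j$ is a new letter and $\beta_j$ does not involve $\zeta_1,\dots,\zeta_j$. Hence $\pi_S$ embeds there, and
$$Q(E\vee S)=\pi_S*F(\text{new letters other than the }\zeta_j).\tag{1}$$

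## 4. Proof of the recolouring theorem

We induct on formulas, suppressing parameters from $\mathcal B$.

Sending each new letter to its original label takes $u_R$ to $u$ and fixes $K$. So false atomic formulas stay false. A true instance of $xy=z$ is protected by three pairings and $3b$ frozen positions, by (N3). Equality needs one pairing. An element of $P$ is protected by freezing all its positions. Boolean combinations are handled by joins.

Suppose the theorem holds for $\varphi(x,y)$, and let $\psi(x)=\exists y\,\varphi(x,y)$. A quantifier over $\mathcal B$ is treated in the same way, with $y$ empty and the witness carried along as a parameter.

If $\varphi(u,y)$ holds and $E$ protects it, then $E|_u$ protects $\psi$ at $u$, and Lemma 2.2 bounds its complexity. The remaining case follows from the next statement.

> **Proposition 4.1.** In the setting of Section 3, let $\tau$ be a pattern on $u$ above all algebraic patterns. If $\psi(u_\tau)$ holds, then so does $\psi(u)$.

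Indeed, if $\psi(u)$ fails, saturation then shows that some algebraic pattern protects $\psi$ at $u$. Thus every tuple in $M$, with any parameters, has a protecting pattern of finite complexity. By (S) the bound is uniform, and it transfers to the standard universe.

We prove Proposition 4.1 in four steps. We evaluate formulas on tuples of a group $K_0*F$, with $F$ free of internally finite rank, by sending a basis of $F$ to fresh letters outside $\mathcal A_0$. The result is invariant under isomorphisms fixing $K_0$ and under adding free generators, since all the resulting embeddings differ by automorphisms of $\mathbb K$.

### Step 1. A pattern protecting the witness

Let $w=(u_\tau,y)$ satisfy $\varphi$, and let $E_0$ be a protecting pattern of finite complexity. Obtain $E$ from $E_0$ by unfreezing the finitely many frozen classes whose labels lie outside $\mathcal A_0$. Then $E$ has finite complexity, and $E|_u$ is a pattern on $u$ below $\tau$.

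Every subalgebraic $S$ lies below $\tau$, so it is also a pattern on $u_\tau$. The tuples $w_{E\vee S}$ and $w_{E_0\vee S}$ differ by a renaming of fresh letters. Hence
$$\varphi(w_{E\vee S})\quad\text{holds for every subalgebraic }S.\tag{2}$$

From now on "adapted" means adapted to $E|_u$. The group $Q(E\vee S)$ includes the new letters for all of $w$, and (1) still holds.

For adapted $S,S'$, write $S\ll S'$ if $S\le S'$ and $S'$ freezes the end positions of the intervals $e_j$ of $S$. Then $\pi_S$ maps into $\pi_{S'}$. By Proposition 3.3, such an $S'$ exists above any given algebraic pattern.

### Step 2. One expression that is a witness at all later stages

**Claim 1.** There is an adapted $S_1$ with the following property. Write $Q(E\vee S_1)=\pi_{S_1}*F'$ as in (1), and put $W=w_{E\vee S_1}$. For $R\ge S_1$, let $W_R\in Q(R)*F'$ be the image of $W$ under the map that is natural on $\pi_{S_1}$ and the identity on $F'$. Then $\varphi(W_S)$ holds for all adapted $S\gg S_1$.

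*Proof.* For adapted $S$, let $\Omega_S$ be the rose whose petals are the $e_j$ and the frozen classes of $S$. Let $\Sigma_S$ be the pushout of
$$\Omega(E)\longleftarrow\Omega(u)\longrightarrow\Omega_S.$$
As $\Omega(u)$ is connected, $\pi_1\Sigma_S$ is generated by the images of $\pi_1\Omega(E)$ and $\pi_1\Omega_S$.

Call a self-inverse edge of $\Sigma_S$ *extra* if it is not the image of a frozen edge of $\Omega(E)$ or $\Omega_S$. Let $H_S$ be the abelianization of $\pi_1\Sigma_S$ modulo those frozen edges and the $e_j$. It is a quotient of $H_1(\Omega(E))$. By triangularity it has the form $\mathbb Z^{q(S)}\oplus(\mathbb Z/2)^{p(S)}$, and the extra edges are a basis of its torsion subgroup.

Glue the vertices carrying extra edges to the base point. Let $B_S\le Q(E\vee S)$ be generated by $K_0$ and the values of based loops in the resulting graph. All frozen edges are now loops at the base point. Hence $B_S$ is a free factor of $Q(E\vee S)$, of finite rank over $K_0$ and with free complement.

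The group $B_S$ contains $w_{E\vee S}$ and $\pi_S$. By (1) and Kurosh's theorem,
$$B_S=\pi_S*F_{k(S)}\qquad\text{with }k(S)\text{ finite}.$$

Choose $S_1$ minimizing $(q,k)$ lexicographically, and let $S\gg S_1$. There is a natural map $\Sigma_{S_1}\to\Sigma_S$, and $H_{S_1}\to H_S$ is onto. So $q(S)=q(S_1)$, and torsion maps onto torsion. Thus every extra edge of $\Sigma_S$ comes from one of $\Sigma_{S_1}$.

It follows that $B_S$ is generated by $\pi_S$ and the image of $B_{S_1}$. We obtain a surjection
$$\pi_S*F_{k(S_1)}\longrightarrow B_S=\pi_S*F_{k(S)}.$$
By minimality and Lemma 2.3, it is an isomorphism.

Write $\pi_{S_1}*F'=\pi_{S_1}*F_{k(S_1)}*F''$ with $F''$ free. Pushing out along $\pi_{S_1}\to\pi_S$ gives $\pi_S*F'\cong B_S*F''$. This isomorphism fixes $K_0$ and takes $W_S$ to $w_{E\vee S}$. Now apply (2). ∎

For subalgebraic $R\ge S_1$, consider the image of $\pi_{S_1}$ in $Q(R)$, with its Kurosh decomposition relative to $K_0$. Minimize the finite number $p+2q$ of Lemma 2.3, and take an adapted $S_2\gg S_1$ above a minimizing pattern. Then:
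$$\text{the image of }\pi_{S_1}\text{ in }Q(S_2)\text{ injects into }Q(R)\text{ for all subalgebraic }R\ge S_2.\tag{3}$$

### Step 3. Controlling cancellation

We want to substitute the original letters of $u$ into $W$. We must first control the cancellation that this causes.

Call a $u$-word $p$ *taut* if its label is normal and it has a *linking pattern*. This means a pattern of finite complexity on $(u,p)$ that freezes the constants of $p$ and identifies every other position of $p$ with the position of $u$ that it copies.

Call $\sigma\in Q(S_2)$ *taut* if $\sigma_D=p_D$ for some taut $p$ and some algebraic $D\ge S_2$. Letters of $\mathcal A_0$, intervals with algebraic ends, and inverses of taut elements are taut.

**Claim 2.** A product of two taut elements is taut.

*Proof.* Let $p,q$ be taut, and let $\ell$ be the length of the longest common prefix of their labels. Combine the linking patterns with the pairing of these prefixes, and restrict to $u$. By Lemmas 2.2 and 3.1, some algebraic $D$ makes the first $\ell$ letters of $p_D$ and $q_D$ agree. We may assume that $p,q$ are concatenations of constants and arcs of $D$.

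No arc in $p$ contains both place $\ell$ and place $\ell+1$. Otherwise $q$ would cross the same arc at the same places, and the common prefix would be longer. The same holds for $q$. So the next $b$ positions of each word are algebraic or constant, and we may freeze them.

Cancelling the prefixes in $\bar pq$ and applying (N3) now gives a $u$-word with normal label and the correct value in $Q(D)$. It has a linking pattern by Lemma 2.2. ∎

**Claim 3.** Let $p$ be a $u$-word. If $p_{E\vee D}=\gamma_{E\vee D}$ as words, for an interval $\gamma$ of $w$ and an algebraic $D$, then $p$ is taut.

*Proof.* Replacing each class by its label in $w$ shows that $p_\tau$ is the label of $\gamma$. So $p_\tau$ is normal.

A subword of $p$ of length at most $b$ either lies in one interval of $u$, or consists of constants and algebraic positions. In the second case $\tau$ does not change it. So the label of $p$ is normal, by (N2).

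Pair $p_\tau$ with $\gamma$, join with $E\vee D$, and restrict to $(u_\tau,p_\tau)$. This pattern has finite complexity and freezes only letters of $\mathcal A_0$. It is therefore also a pattern on $(u,p)$, and it links $p$. ∎

Let $\mathcal L\subseteq Q(E\vee S_2)$ be the external group of finite products of letters of $\mathcal A_0$ and recoloured intervals of $w$. By (N3), the normal word of an element of $\mathcal L$ is a finite concatenation of such letters and intervals. In particular, its subwords lie in $\mathcal L$.

**Claim 4.** Every element of $\pi_{S_2}\cap\mathcal L$ is taut.

*Proof.* Let $e_1,\dots,e_r$ be the intervals of $S_2$. We prove the claim for $\sigma\in\langle K_0,e_j,\dots,e_r\rangle$, by downward induction on $j$.

If $\sigma\in K_0$, the intervals in its normal word are entirely frozen. Regard them as words of constants, and apply Claims 3 and 2.

In general, write $\sigma=\sigma_0e_j^{\epsilon_1}\sigma_1\cdots e_j^{\epsilon_m}\sigma_m$ in reduced form, with $\epsilon_i=\pm1$ and $\sigma_i\in\langle K_0,e_{j+1},\dots,e_r\rangle$. Substituting $e_j=\zeta\beta$ gives
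$$\sigma=\rho_0\zeta^{\epsilon_1}\rho_1\cdots\zeta^{\epsilon_m}\rho_m,\qquad \rho_i\in\{1,\beta\}\,\sigma_i\,\{1,\beta^{-1}\}.$$
By triangularity, the $\rho_i$ do not involve $\zeta$ in $Q(E\vee S_2)$, and no displayed $\zeta$ cancels. So each $\rho_i$ is a subword of the normal word of $\sigma$. Thus $\rho_i$ and $\sigma_i$ lie in $\mathcal L$. By induction and Claim 2, each $\rho_i$ is taut.

Since $\sigma\in\mathcal L$, it is a finite product of elements $\rho_i$ and of subproducts
$$\sigma'=\zeta^{\epsilon_s}\rho_s\cdots\rho_{t-1}\zeta^{\epsilon_t}$$
whose normal word is a single recoloured interval $\gamma$ of $w$. It suffices to treat $\sigma'$.

By (S), we can choose taut representatives $p_i$ of the $\rho_i$ internally, with a common algebraic $D$. Put $p=\zeta^{\epsilon_s}p_s\cdots p_{t-1}\zeta^{\epsilon_t}$. Then $p_D$ has value $\sigma'_D$.

The word $(p_i)_{E\vee D}$ and the corresponding part of $\gamma_{E\vee D}$ are normal and have the same value, so they are equal. Hence $p_{E\vee D}=\gamma_{E\vee D}$, and Claim 3 applies. ∎

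### Step 4. A witness over $u$

Write the $y$-coordinate of $W_{S_2}$ as $\sigma_0f_1\sigma_1\cdots f_m\sigma_m$. Here the $f_i$ are letters of $F'$, the $\sigma_i$ lie in the image of $\pi_{S_1}$, and $\sigma_i\ne1$ whenever $f_{i+1}=\bar f_i$.

We check that each $\sigma_i$ lies in $\mathcal L$. The expression of $y_{E\vee S_1}$ in $\pi_{S_1}*F'$ arises from finitely many successive substitutions $\zeta_j\mapsto e_j\beta_j^{-1}$, using the data of $S_1$. Each prefix of the unreduced result has the value of a prefix of $y$ times finitely many intervals of $u$. Each $\sigma_i$ is the image of a subword of this result. Mapping to $Q(E\vee S_2)$ therefore gives $\sigma_i\in\mathcal L$.

By Claim 4 and (S), choose taut representatives $p_i$ of the $\sigma_i$ internally, with a common algebraic $D\ge S_2$. Let $y'$ be the word
$$p_0f_1p_1\cdots f_mp_m,$$
read with the original labels of $u$. By (3), $p_i$ is nonempty whenever $\sigma_i\ne1$. So $y'$ is normal. We show that $\varphi(u,y')$ holds.

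Let $E'$ protect $\varphi$ at $(u,y')$ and have finite complexity. Split each generating pairing into the part from its first to its last $F'$-letter, if there is one, and at most two other parts.

The parts of the first kind match whole words $p_i$ with whole words $p_j^{\pm1}$ of the same label. By the linking patterns, Lemma 3.1 and (S), one algebraic $D'\ge D$ gives the same recolouring to both words of every such pair.

The other parts, and the frozen generators, involve only finitely many $p_i$. Join them with the linking patterns of these $p_i$, and restrict to $u$. This gives a pattern $E''$ of finite complexity.

For any $R\ge D'\vee E''$, recolour $u$ and all the $p_i$ by $R$, leaving the $f_i$ unchanged. This respects every generator of $E'$, and the result is $W_R$. Hence
$$\varphi(u,y')\iff\varphi(W_R).$$

Choose $S\ge D'$ adapted to $E|_u\vee E''$, and take $R=E|_u\vee E''\vee S$. By (1), $\pi_S$ is a free factor of $Q(R)$. So $\varphi(W_R)\iff\varphi(W_S)$.

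But $S$ is also adapted to the smaller pattern $E|_u$, and $S\gg S_1$. So $\varphi(W_S)$ holds by Claim 1. This proves Proposition 4.1 and Theorem 2.1. ∎

## 5. Two general criteria

Let $G$ act freely on a set $X$. A *tripod system* assigns to all $x,y\in X$ a finite sequence $[x,y]$ from $x$ to $y$, called a *normal path*, such that for some $b$:

- **(T1)** $[x,x]=(x)$, and normal paths are closed under translation, reversal and passing to subpaths.
- **(T2)** A sequence is normal if its subpaths of length at most $b$ are.
- **(T3)** At most $b$ points of $[x,y]$ lie outside $[x,z]\cup[z,y]$.

The system is *rich* if there are $o\in X$ and noncommuting $g,h\in G$ with the following property: for every positive word in $g,h$, the corresponding concatenation of translates of $[o,go]$ and $[o,ho]$ is normal.

A tripod system yields a tripod normal form as follows. Choose orbit representatives $X_0\ni o$. Put $K=G*F(s_x:x\in X_0\setminus\{o\})$ and $s_o=1$. Give the orbit of a pair $(x,gx')$, with $x,x'\in X_0$, the value $s_x^{-1}gs_{x'}$.

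By the free product normal form, each element of $K$ is uniquely a product of orbits of pairs of distinct points, in which no factor ends in the orbit where the next begins. Replace each pair by its normal path. The letters are the orbits of normal paths of length one.

Properties (N1) and (N2) are immediate. For (N3), suppose $[x,y]$ and $[y,z]$ do not backtrack at $y$. By (T1) they meet only in $y$, and they share with $[x,z]$ an initial and a terminal segment respectively. By (T3), boundedly many points of the three paths remain.

**Theorem 5.1.** Suppose $G$ has a rich tripod system. Let $\mathcal B$ be a local structure whose sort $P$ is contained in $G$. Then $\mathcal B[G]\prec\mathcal B[G*F]$ for every free group $F$.

*Proof.* Let $G_0$ be generated by $G$ and a possibly empty set of fresh letters, with infinitely many fresh letters left over. It suffices to prove $\mathcal B[G_0]\prec\mathcal B[\mathbb K]$. We use the Tarski–Vaught test and Merzlyakov's small cancellation idea [Me].

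Suppose $\varphi(u,y)$ holds, with $u$ in $G_0$. After an automorphism fixing $G_0$, we may assume that $y=y(t_1,\dots,t_k)$ lies in $G_0*\langle t_1,\dots,t_k\rangle$, with the $t_i$ fresh. Let $N$ be given by Theorem 2.1.

Fix $\varepsilon<1/(200(N+1))$. For suitable large $L$ there are positive words $c_1,\dots,c_k$ in $gh$ and $hg$, of normal length $L$, such that no word of length at least $\varepsilon L$ occurs at two places in the $c_i^{\pm1}$. Indeed, $gh$ and $hg$ are distinct normal words of equal length. So for a random choice, each of the $O(L^2)$ possible coincidences has exponentially small probability.

Substitute $c_i$ for $t_i$, and normalize. At a junction $cac'$, with $a\in G_0$, at most $\varepsilon L+O(1)$ letters cancel. Otherwise uniqueness of long subwords would give $c'=\bar c$ and $a=1$. So each copy of $c_i^{\pm1}$ survives, except for at most $2\varepsilon L$ letters at each end.

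Let $E$ protect $\varphi$ at $(u,y(c))$, with complexity at most $N$. Consider a generating pairing of length at least $20\varepsilon L$. By uniqueness of long subwords, it can match a position in the middle third of a copy of $c_i$ only with the same position in another copy.

The shorter pairings and the frozen generators touch fewer than $L/3$ places. So there is a place in the middle third of $c_i$ none of whose copies they touch.

Recolour the copies of that place by $t_i$, and freeze everything else. This pattern lies above $E$. Its result is $(u,y(c_1't_1c_1'',\dots,c_k't_kc_k''))$, with $c'_i,c''_i\in K$. That is the image of $(u,y)$ under an automorphism fixing $K$ and $G_0$. Hence $\varphi(u,y(c))$ holds, and $y(c)\in G_0$. ∎

Taking $G=F_2$ acting on its Cayley tree recovers $F_2\prec F_n$.

Let $P\ni1$ be a symmetric generating set of $G$. Call $(G,P)$ *tripodal* if there are a rich tripod system and representatives $X_0$ for which the following are bounded:

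- the lengths of $[o,x]$ for $x\in X_0$, and of $[o,go]$ for $g\in P$;
- the word length $|g|_P$, whenever $[x,gx']$ has length one for some $x,x'\in X_0$.

Write $\mathbb K=G*F$, where $F$ is free on the $s_x$ and the fresh letters. Normal length on $\mathbb K$ is then bi-Lipschitz to word length in $P$ and this basis.

**Theorem 5.2.** Let $(G,P)$ and $(G',P')$ be tripodal. Let $\mathcal B\equiv\mathcal B'$ be local structures on $P$ and $P'$, in a language containing all the relations $x_1\cdots x_n=1$. Then $\mathcal B[G]\equiv\mathcal B'[G']$.

The two tripod systems need not be definable, or related to each other.

*Proof.* Take $\mathbb K=G*F$ and $\mathbb K'=G'*F$, with the same $F$ of large rank. By Theorem 5.1 it suffices to compare these. By the Keisler–Shelah theorem, $\mathcal B^{\mathcal U}\cong\mathcal B'^{\mathcal U}$ for some ultrafilter $\mathcal U$.

In $\mathbb K^{\mathcal U}$, let $L_0$ be the subgroup of elements of finite length. Let $L$ be the subgroup of elements whose normal words use finitely many distinct letters. Define $L_0'$ and $L'$ similarly.

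*First, $\mathcal B^{\mathcal U}[L]\prec\mathcal B^{\mathcal U}[\mathbb K^{\mathcal U}]$.* Suppose $\varphi(u,y)$ holds with $u$ in $L$. Take a protecting pattern of finite complexity, additionally freeze all positions of $u$, and recolour. This leaves $u$ unchanged.

The new witness consists of finitely many distinct frozen letters and copies of finitely many arcs. These arcs use disjoint sets of new letters, each letter once. An automorphism fixing $K$ and the frozen letters turns each arc into a single letter. This gives a witness in $L$, so the Tarski–Vaught test applies. The same holds for $L'$.

*Second, these two substructures are isomorphic.* The isomorphism of local structures, together with the identity on the basis of $F^{\mathcal U}$, induces a bi-Lipschitz isomorphism $\theta\colon L_0\to L_0'$. For a normal word in $L$, put
$$\hat\theta(a_1\cdots a_m)=\theta(a_1)\cdots\theta(a_m).$$
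This product is internal, because only finitely many letters occur. By (N3), $\hat\theta$ is a homomorphism extending $\theta$. Define $\widehat{\theta^{-1}}$ on $L'$ in the same way.

Suppose $m$ is infinite. Cut the displayed product into pieces of between $n$ and $2n$ factors, where $n$ is a large standard integer. We claim that the cancellation between the normal words of consecutive pieces is bounded independently of $n$.

Multiplying by one factor changes only boundedly many letters at the end of a normal word. So if a word $a$ cancels, there are a terminal subproduct $x$ of the first piece and an initial subproduct $y$ of the second with both $x^{-1}$ and $y$ boundedly close to $a$. Then $xy$ has bounded length. Since $\theta$ is bi-Lipschitz, $xy$ has boundedly many factors, and this bounds $|a|$.

For large $n$, properties (N2) and (N3) now show that the whole product is normalized by separate changes near the junctions. Only finitely many distinct pieces occur. Hence the product lies in $L'$, and $\widehat{\theta^{-1}}$ sends it back to $a_1\cdots a_m$. By symmetry, $\hat\theta$ is the required isomorphism. ∎

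## 6. Proof of Theorem A

The group $G$ has an action on a hyperbolic space with a loxodromic WPD element $z$ whose maximal elementary subgroup is $\langle z\rangle$ [DGO, §6.2]. This subgroup is malnormal. The translates of a quasi-axis of $z$, indexed by $\mathbf Y=G/\langle z\rangle$, satisfy the projection axioms of [BBF].

By [BBFS, Theorem 4.1], a bounded equivariant change of the projection distances $d_Y$ makes them satisfy the strong projection axioms. Fix a large $\kappa$. Join distinct $Y,Y'$ by an edge if no other $Z$ has $d_Z(Y,Y')>\kappa$.

We use the following results from [BBFS, Proposition 2.3 and Lemmas 2.4, 3.1, 3.6]:

- Any two vertices are joined by a unique *standard path*, namely an edge path $Y_0,\dots,Y_n$ with $d_{Y_i}(Y_{i-1},Y_{i+1})>\kappa$ for $0<i<n$.
- In a triangle of standard paths, at most two vertices of each side lie outside the other two sides.

Let $X$ be the set of oriented edges. The action on $X$ is free, by malnormality. Given $p,q\in X$, let $Y_0,\dots,Y_n$ be the standard path between their origins. Define $[p,q]$ to be
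$$p,\ (Y_0,Y_1),\ (Y_1,Y_0),\ (Y_1,Y_2),\ \dots,\ (Y_n,Y_{n-1}),\ q,$$
with consecutive repetitions merged. The first result above gives (T1) and (T2), and the second gives (T3).

For richness, let $Y$ be the vertex fixed by $z$, and let $o=(Y,aY)$ be an edge. For all large $n$ we have $d_Y(a^{-1}Y,z^naY)>\kappa$. So positive words in $g=az^n$ and $h=az^{n+1}$ give normal paths. These two elements do not commute, since $a$ does not commute with $z$.

Theorem 5.1 now proves Theorem A. ∎

## 7. Proof of Theorem B

We may delete trivial vertex groups. To treat both parts together, give each vertex group $G_v$ the *support* $U_v=\{v\}$. When the extra generator $t$ is present, give $G_t=\langle t\rangle$ the support $U_t=U$. Thus distinct vertex groups $G_i,G_j$ commute exactly when $U_i\subseteq U_j^\perp$. For $\Lambda\subseteq\Gamma$, put
$$G_\Lambda=\langle G_i:U_i\subseteq\Lambda\rangle,\qquad P_\Lambda=\bigcup_{\Delta\subsetneq\Lambda}G_\Delta.$$

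We use the usual normal form for graph products, and the following facts from [AM, §3]. Parabolic subgroups are closed under intersection, and chains of them have bounded length. If $B$ is generated by vertex groups and $g$ is shortest in $BgB$, then $B\cap gBg^{-1}$ is generated by the vertex groups of $B$ adjacent to all those occurring in $g$.

**Lemma 7.1.** Suppose $\Lambda$ is irreducible, is not the support of a vertex group, and $G_\Lambda$ is not infinite dihedral. Then $(G_\Lambda,P_\Lambda)$ is tripodal.

*Proof.* Work inside $\Lambda$, and fix $v\in\Lambda$. The group $G_\Lambda$ splits as a star of groups. The central group is $B=G_{\Lambda\setminus\{v\}}$. For each $i$ with $v\in U_i$ there is a leaf group $G_i\times G_{U_i^\perp}$, attached along $G_{U_i^\perp}$.

Let $T$ be the Bass–Serre tree, and let $*$ be the central vertex fixed by $B$. By irreducibility and the exclusion of the dihedral group, $T$ is minimal and is not a line. No end is fixed, since the group is generated by elliptic elements.

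*Markers.* Enlarge the graph product to a group $\tilde G$ by adding, for each $w\in\Lambda$, an infinite cyclic vertex group adjacent exactly to the $G_i$ with $w\notin U_i$. The analogous tree for $\tilde G$ contains $T$. Call a segment of $T$ *full* if its pointwise stabilizer in $\tilde G$ is trivial.

If $g\in P_\Lambda$, then $[*,g*]$ is not full. If $g\notin P_\Lambda$ is shortest in $BgB$, then $[*,g*]$ is full. Such an element $g$ exists: multiply nontrivial vertex elements along a closed walk from $v$ that visits every vertex of the complement graph of $\Lambda$.

A *marker* is a segment that is minimal among full segments of odd length. Odd segments cannot be flipped, so $G_\Lambda$ acts freely on the set $X$ of markers.

Along any geodesic, a vertex $c$ lies in boundedly many markers. Indeed, let $[x,y]$ and $[x',y']$ be markers containing $c$, with $x$ before $x'$ at even distance. Then $y$ is before $y'$. The stabilizers of $[x,c]$ and $[x',c]$ differ, since otherwise $[x',y]$ would be full and odd. The bound on chains of parabolic subgroups gives the assertion.

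*Normal paths.* Define the *corridor* of distinct markers $p,q$ as follows.

- If they share an edge, it is $p\cup q$ when that is a segment, and is empty otherwise.
- If they share no edge, it is the bridge between them, possibly a point. Extend it by $p$ if it meets $p$ at an endpoint of $p$, and likewise for $q$.

Let $[p,q]$ list $p$, then the other markers in the corridor in order, then $q$. Equivalently, a marker $m\ne p,q$ occurs exactly when $p\setminus m$ projects to one endpoint of $m$ and $q\setminus m$ projects to the other.

For such an $m$, the corridor of $p,q$ is the union of those of $p,m$ and $m,q$, which overlap exactly in $m$. Conversely, segments that overlap successively in this way form a segment. This gives (T1) and (T2).

Suppose $m\in[p,q]$ lies in neither $[p,r]$ nor $[r,q]$. Then an endpoint of $r$ outside $m$ projects into the interior of $m$. So $m$ contains one of two specified points of the corridor, which gives (T3).

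For richness, fix an oriented marker $o$ with endpoint $*$. For a minimal action with no invariant line or end, any half-tree can be translated into any other. Choose $g,h$ sending the half-tree that begins with the first edge of $o$ into two disjoint half-trees beyond $o$. These elements satisfy the definition of richness.

*Lengths.* Choose representatives $X_0$ having $*$ as an endpoint. For markers $p\ni x$ and $q\ni y$, the length of $[p,q]$ exceeds the number of markers in the segment from $x$ to $y$ by at most a constant. This gives the first bound in the definition of tripodal.

Now let $p,q\in X_0$, and suppose $[p,gq]$ has length one. Then $[*,g*]$ is covered by two markers and a bridge containing no marker. So it is a concatenation of boundedly many non-full segments between translates of $*$. Each contributes an element of $BP_\Lambda B$. This bounds $|g|_{P_\Lambda}$. ∎

**Lemma 7.2.** Let $\Lambda$ be irreducible. The relation $x_1\cdots x_n=1$ on $P_\Lambda$ is definable in the structure consisting of the groups $G_\Delta$, $\Delta\subsetneq\Lambda$, and their inclusions. The formula depends only on $\Lambda$ and $n$.

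*Proof.* A *move* merges two adjacent factors lying in a common $G_\Delta$, or does the reverse. Two nontrivial factors whose supports are completely adjacent can be exchanged in two moves. Indeed, the union of their supports is a join, and so is a proper subset of $\Lambda$.

We show that boundedly many moves turn $x_1\cdots x_n$ into a product of $n$ elements of $P_\Lambda$ whose reduced expressions concatenate to a reduced expression. Assume this has been done for the first $n-1$ factors, and let $x_n\in G_\Delta$.

Take the largest terminal part of $x_1\cdots x_{n-1}$ lying in $G_\Delta$. It gives factorizations $x_i=x_i'c_i$, where $c_i$ commutes syllable by syllable with $x_j'$ for $i<j<n$. Move the $c_i$ to the right and merge them with $x_n$. The result is reduced.

A reduced product is trivial only if all its factors are. So the relation holds exactly when a bounded number of moves makes every factor trivial. This is a first-order condition. ∎

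*Proof of Theorem B.* In part (2), let $G'$ denote the group with the extra generator $t$. For the assertions about $\prec$, name all elements of the groups $G_v$ by constants.

Let $\mathcal K$ be a family of subsets of $\Gamma$ that contains the singletons and is closed under subsets. Let $\mathcal G_{\mathcal K}$ be the many-sorted structure consisting of the groups $G_\Delta$, $\Delta\in\mathcal K$, with their inclusions. We prove $\mathcal G_{\mathcal K}\equiv\mathcal G'_{\mathcal K}$, adding one minimal missing set $\Lambda$ at a time.

The initial case is a disjoint union of elementarily equivalent structures. In part (2), we add the proper subsets of $U$ first and $U$ next. There are four cases.

- **$\Lambda$ is a join.** Then $G_\Lambda$ is the direct product of two existing sorts. It and the inclusions into it are uniformly interpretable.
- **$\Lambda$ consists of two nonadjacent vertices with groups of order two.** Both sides acquire the same dihedral group, attached along finitely many definable elements. This preserves elementary equivalence.
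- **$\Lambda=U$ in part (2).** The two structures built so far are equal, and $G'_U=G_U*\mathbb Z$. Apply Lemma 7.1 to $G_U$, and then Theorem 5.1.
- **Any other $\Lambda$.** By Lemma 7.2, we may adjoin the sort $P_\Lambda$ and its product relations, by the same interpretation on both sides. Apply Lemma 7.1 and Theorem 5.2.

At the last step $\Lambda=\Gamma$, and the theorem follows. ∎

## 8. Proof of Theorem C

By Theorem B(2), deleting a removable vertex does not change the theory of $A(\Gamma)$. It remains to show that a graph without removable vertices is determined by the theory of its group. This also proves that the core is unique.

A *domain* is an irreducible set $U$ with $U^{\perp\perp}=U$. If $W$ is irreducible, then $W^{\perp\perp}$ is a domain: a join factor of it not containing $W$ would lie in $W^\perp$, which is impossible.

Let $\mathcal D(\Gamma)$ be the finite graph of domains, with $U$ adjacent to $V$ when $U\subseteq V^\perp$. Mark the domains that are singletons.

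**Lemma 8.1.** The marked graph $\mathcal D(\Gamma)$ is an elementary invariant of $A(\Gamma)$.

*Proof.* Call an element *pure* if it is not a proper power and is conjugate to a cyclically reduced element with irreducible support.

We use Servatius's theorem [Ser]. A cyclically reduced element $g$ is a product of powers of pure elements $r_1,\dots,r_k$, one for each join factor of its support, and
$$C(g)=\bigcap_iC(r_i)=\langle r_1\rangle\times\dots\times\langle r_k\rangle\times A(\operatorname{supp}(g)^\perp).$$
Let $\mathcal P$ be the graph of cyclic subgroups generated by pure elements, with distinct commuting subgroups adjacent.

The centre $Z_g$ of $C(g)$ is free abelian, and its pure elements form a basis up to inversion. Let $Z_g^+$ be generated by the elements of $Z_g$ whose centralizer is strictly larger than $C(g)$. It is spanned by the pure elements with that property. Each of its elements is a product of at most $|\Gamma|$ such generators, so it is definable.

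Thus the number $d(g)$ of members of $\mathcal P$ with centralizer $C(g)$ is definable, by
$$2^{d(g)}=[Z_g:Z_g^2Z_g^+].$$
These members have distinct cyclic supports, so they can be numbered in a conjugation-invariant way. Hence $\mathcal P$, with its conjugation action, is interpreted as the set of pairs $(C(g),i)$ with $1\le i\le d(g)$. Distinct pairs are adjacent when the corresponding elements $g$ commute.

If a cyclically reduced pure element has support $W$, its neighbours in $\mathcal P$ are the members lying in $A(W^\perp)$, and they generate that subgroup. Identify two members of $\mathcal P$ when they have the same neighbours up to conjugation. The classes then correspond to the domains $W^{\perp\perp}$.

Two domains are adjacent exactly when their classes contain adjacent members. A domain is a singleton exactly when all members of its class are conjugate. This interprets $\mathcal D(\Gamma)$, uniformly over graphs of bounded size. ∎

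**Lemma 8.2.** A graph without removable vertices is determined by $\mathcal D(\Gamma)$.

*Proof.* Let $m(U)$ be the number of vertices $v$ with $v^{\perp\perp}=U$. The graph $\Gamma$ is obtained from $\mathcal D(\Gamma)$ by replacing each $U$ with $m(U)$ pairwise nonadjacent copies. So it suffices to determine $m$.

Let $U^-$ be the union of the domains properly contained in $U$. Then $m(U)=|U\setminus U^-|$. There are three cases.

1. **$U^-$ is empty.** All vertices of $U$ have the same link, and three of them would make one removable. So $m(U)=1$ if $U$ is marked, and $m(U)=2$ otherwise.
2. **$U^-$ is irreducible and $(U^-)^\perp=U^\perp$.** Then $|U^-|\ge2$, and any vertex of $U\setminus U^-$ would be removable. So $m(U)=0$.
3. **Neither holds.** Then $U^-\ne U$, so $m(U)\ge1$. Suppose $v,v'$ are distinct vertices of $U\setminus U^-$, and take $w\in U^-$. The set $\{v',w\}$ is irreducible and has $\{v',w\}^\perp=v^\perp$, so $v$ is removable. Hence $m(U)=1$.

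These cases can be read from $\mathcal D(\Gamma)$. The set $U^\perp$ is the union of the neighbours of $U$. So $V\subseteq U$ exactly when every neighbour of $U$ is a neighbour of $V$. The set $U^-$ is irreducible exactly when the smaller domains form an irreducible set in $\mathcal D(\Gamma)$. Finally, $(U^-)^\perp$ is the union of their common neighbours. ∎

Lemmas 8.1 and 8.2 complete the proof of Theorem C. ∎
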